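\documentclass{amsart}

\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title{A Riemann mapping theorem for the Witten equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all bounded solutions on the plane of the Witten equation in one variable. The target is any Riemann surface with any conformal metric, and the superpotential $W$ is any nonconstant holomorphic function. Apart from vacua and solitons, each solution is a diffeomorphism onto a sheet of $W$ over a convex polygon whose vertices are critical values. A sheet with $k$ vertices carries exactly an $\R^{k-3}$ of solutions modulo translation. This proves the conjectured Riemann mapping theorem for $\zeta$-instantons. For polynomials of degree at least three, every solution is bounded. As an application we prove, in dimension one and with coefficients in $\F_2$, the conjecture of Gaiotto--Moore--Witten and Kapranov--Kontsevich--Soibelman that the algebra of the infrared computes the Fukaya--Seidel category.
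\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Witten equation
$$
\bar\partial u_i+\overline{\frac{\partial W}{\partial u_i}}=0
$$
is the field equation of the Landau--Ginzburg A-model. Its analysis on spin curves was begun by Fan, Jarvis and Ruan \cite{FJR1}, who found that Ramond marked points allow nonzero solutions and proved compactness theorems for them. They later perturbed $W$ to a Morse function and built a virtual cycle and a cohomological field theory \cite{FJR2,FJR3}. That theory counts solutions without finding them. The radial solutions of \cite{FJR1} and the gradient lines of \cite{FJR2}, which can be found, come from ordinary differential equations.

The basic two-dimensional solutions live on the plane. They approach different critical points of $W$ in different sectors, and the sectors are separated by one-dimensional solutions called solitons. They appeared in physics in 1999 as domain wall junctions \cite{GT,CHT}, with numerical evidence for their existence \cite{Sa} and an exact solution in a special model \cite{OINS}. Gaiotto, Moore and Witten \cite{GMW1} call them $\zeta$-instantons. By counting them they define an $A_\infty$-algebra, the algebra of the infrared, and they argue that it computes the Fukaya--Seidel category of $W$. Kapranov, Kontsevich and Soibelman \cite{KKS} gave the algebraic part a mathematical form and stated this equivalence as a conjecture. Related approaches to the Fukaya--Seidel category through the Witten equation are developed in \cite{H,FJY,Wa}.

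The input to this construction is the space of solutions, whose existence is assumed in \cite{GMW2}. In one variable there is an expected answer: a solution should fill the region bounded by its solitons, and a triangular region should carry exactly one solution up to translation. Khan and Moore compute with this principle, and call it the conjectured Riemann mapping theorem for $\zeta$-instantons \cite{KM2}; see also \cite{KM1}. We prove it here, show that there are no other solutions, and deduce the conjecture on the Fukaya--Seidel category in dimension one.

Let $X$ be a connected Riemann surface with a smooth conformal metric $\rho|dx|^2$, and let $W:X\to\C$ be holomorphic and nonconstant. We study smooth maps $u:\C\to X$ satisfying
\begin{equation}\label{witten}
\frac{\partial u}{\partial\bar z}+\frac{1}{\rho(u)}\overline{W'(u)}=0.
\end{equation}
The phase $\zeta$ of \cite{GMW1} can be absorbed in $W$. A solution is \emph{bounded} if its image is relatively compact. We identify $\C$ with $\R^2$, write $p\cdot z$ for the Euclidean product, and put
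$$
w=-\overline W:X\to\R^2 .
$$
For every solution, $w\circ u$ is the gradient of a function $f$ (Lemma \ref{potential}). We call $f$ a \emph{potential} of $u$. It is unique up to a constant.

A \emph{$W$-polygon} is a pair $(P,\sigma)$, where $P\subset\R^2$ is a compact convex polygon with nonempty interior, $\sigma:P\to X$ is a continuous section of $w$, and $\sigma(p)$ is a critical point of $W$ exactly when $p$ is a vertex. A \emph{$W$-segment} is defined in the same way, with $P$ a segment. Each $W$-segment carries a solution which is constant in the direction orthogonal to $P$ and is unique up to translation (Lemma \ref{one-dim}). These are the \emph{solitons}. The constant maps to critical points are the \emph{vacua}. For a vertex $p_i$ of a polygon $P$, let $N_i$ be the open cone of vectors $e$ such that $e\cdot p_i>e\cdot p$ for all other $p\in P$. Our main theorems are the following.

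\begin{thm}[\bf Riemann mapping theorem]\label{main1}
Let $(P,\sigma)$ be a $W$-polygon with vertices $p_1,\dots,p_k$. For every $c\in\R^k$ there is exactly one solution $u_c:\C\to\sigma(P)$ having a potential $f_c$ with
$$
\inf_z\,\bigl(f_c(z)-p_i\cdot z\bigr)=c_i,\qquad i=1,\dots,k .
$$
These solutions have the following properties.
\begin{enumerate}
\item The Hessian of $f_c$ is positive definite, and $u_c$ is a diffeomorphism from $\C$ onto $\sigma(\Int P)$.
\item If $z\in N_i$ and $\dist(z,\partial N_i)\to\infty$, then $u_c(z)\to\sigma(p_i)$. If $n$ is the outer normal of an edge, then $u_c(tn+\cdot)$ converges to a soliton of that edge as $t\to+\infty$.
\item We have $0\le f_c(z)-\max_i(p_i\cdot z+c_i)\le C$ with $C$ independent of $c$, and $\sup|f_c-f_{c'}|=\max_i|c_i-c_i'|$.
\item Let $\M(P,\sigma)$ be the set of all $u_c$, with the $C^\infty_{loc}$ topology. Then $c\mapsto u_c$ induces a homeomorphism $\R^k/\R(1,\dots,1)\cong\M(P,\sigma)$, and the quotient of $\M(P,\sigma)$ by translations is $\R^{k-3}$.
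\end{enumerate}
In particular, a $W$-triangle carries exactly one such solution up to translation.
\end{thm}

\begin{thm}[\bf Classification]\label{main2}
Every bounded solution of \eqref{witten} is a vacuum, is a soliton, or belongs to $\M(P,\sigma)$ for a unique $W$-polygon $(P,\sigma)$. If $X=\C$ with the flat metric and $W$ is a polynomial of degree at least $3$, then every solution of \eqref{witten} is bounded.
\end{thm}

\begin{thm}[\bf Algebra of the infrared]\label{main3}
Suppose that $W$ is proper and has finitely many critical points, all non-degenerate. Suppose that the critical values are distinct and that no three are collinear. Fix a generic half-plane and use coefficients in $\F_2$. Then the algebra of the infrared defined by the rigid solutions of \eqref{witten} is a differential algebra, and it is quasi-isomorphic to the directed Fukaya--Seidel algebra of $W$.
\end{thm}

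\begin{rem}
Theorems \ref{main1} and \ref{main2} allow degenerate critical points and critical values in any position. They assume no symmetry, and Theorem \ref{main2} assumes nothing about the behavior of a bounded solution at infinity. The resulting list of solutions does not depend on the metric.
\end{rem}

\begin{rem}
The results are about one variable, and about sums of superpotentials in one variable. In Theorem \ref{main3} we do not treat signs or gradings, and a solution is called rigid if it is isolated modulo translation. Proposition \ref{infinitesimal} shows that such solutions are also infinitesimally rigid. We make no claim about general superpotentials in several variables.
\end{rem}

The proof starts from the identity $\bar\partial W(u)=-|W'(u)|^2$, which is the source of the estimates in \cite{FJR1}. Since its right side is real, it produces the potential $f$. In one variable, the first order system then becomes locally a scalar equation $\Delta f=H(\nabla f)$, which has a maximum principle. Our comparison argument adapts the concavity maximum principle of Korevaar \cite{Ko}. The barriers are of the kind used for travelling graphs in \cite{MRR}.

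In Section 2 we derive the scalar equation, and Section 3 gives examples. Section 4 attaches a $W$-polygon to every bounded solution that is not a vacuum or a soliton. Theorems \ref{main1} and \ref{main2} are proved in Section 5, and Theorem \ref{main3} in Section 6.

\section{The Witten equation as a scalar equation}

The function $U=2|W'|^2/\rho$ is globally defined on $X$, and it vanishes exactly at the critical points. For a unit vector $e$ we write $f_e=e\cdot\nabla f$.

\begin{lm}\label{potential}
If $u$ is a solution, there is a smooth function $f$ with
\begin{equation}\label{scalar}
\nabla f=w\circ u,\qquad \Delta f=U\circ u .
\end{equation}
Conversely, a smooth map $u$ which avoids the critical points and satisfies \eqref{scalar} is a solution.
\end{lm}

\begin{proof}
For any smooth $u$, the vector field $G=w\circ u$ satisfies
$$
\operatorname{div}G+\sqrt{-1}\operatorname{curl}G=2\partial_zG=-2\,\overline{W'(u)\,u_{\bar z}} .
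$$
The right side equals $U(u)$ if and only if $W'(u)$ times the left side of \eqref{witten} vanishes.
\end{proof}

\begin{lm}\label{basic}
Let $K\subset X$ be compact, and let $A$ be the finite set of values of $w$ at the critical points in $K$.
\begin{enumerate}
\item There is a bounded function $b:K\to\R^2$ with $dU=b\cdot dw$ on $K$.
\item If $A\ne\emptyset$, there are $\gamma\in(1,2)$ and $\kappa>0$ such that $U\ge\kappa\dist(w,A)^\gamma$ on $K$.
\item For every $\epsilon>0$ there is $\delta>0$ such that a connected subset of $K$ has diameter less than $\epsilon$ whenever its image under $w$ has diameter less than $\delta$.
\item The solutions with values in $K$ have uniformly bounded derivatives of every order. They form a compact set in $C^\infty_{loc}$.
\end{enumerate}
\end{lm}

\begin{proof}
In a chart, $|dU|\le C|W'|$ and $dw$ is $|W'|$ times an isometry. This gives (1). Near a point $x_0$ where $W-W(x_0)$ vanishes to order $r\ge2$, the function $U$ is comparable to $|w-w(x_0)|^{2(r-1)/r}$. This gives (2). If (3) failed, a Hausdorff limit of counterexamples would be a connected subset of a fiber of $W$ with more than one point.

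For (4), both $G=w\circ u$ and $\partial_zG$ are uniformly bounded, so $G$ is uniformly H\"older continuous. By (3), the maps $u$ are uniformly equicontinuous. On discs of a fixed radius they therefore take values in coordinate charts, and elliptic regularity for \eqref{witten} gives the bounds.
\end{proof}

Differentiating \eqref{scalar} and using (1), we obtain for every bounded solution
\begin{equation}\label{linear}
\Delta f_e=b(u)\cdot\nabla f_e .
\end{equation}
The coefficients are bounded, so the strong maximum principle applies to $f_e$. This is where we use that $X$ has dimension one. Note also that if $f_e$ is constant, then $\partial_e(w\circ u)=\nabla f_e=0$. In that case $u$ is constant in the direction $e$, because the fibers of $w$ are discrete.

For a $W$-polygon or a $W$-segment, put $H=U\circ\sigma$. By Lemma \ref{basic}, $H$ is Lipschitz on $P$ and smooth on its relative interior. It vanishes at the vertices and satisfies
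\begin{equation}\label{lower}
H(p)\ge\kappa\min_i|p-p_i|^\gamma .
\end{equation}
By Lemma \ref{potential}, the solutions with values in the image of the relative interior of $P$ are the maps $\sigma\circ\nabla f$, where
\begin{equation}\label{HJ}
\Delta f=H(\nabla f)
\end{equation}
and $\nabla f$ takes values in that relative interior.

\begin{lm}\label{one-dim}
A bounded solution which is constant in the direction $e$ is either a vacuum or maps onto $\sigma$ of the relative interior of a $W$-segment orthogonal to $e$. Each $W$-segment carries exactly one such solution up to translation.
\end{lm}

\begin{proof}
Let $y$ be the coordinate orthogonal to $e$. Then $f=s\,e\cdot z+F(y)$ with $s$ constant, and $F''=U(u)$. Equation \eqref{witten} is an autonomous ordinary differential equation whose rest points are the critical points. If $u$ is not a vacuum, it avoids them, and $F'$ is bounded and strictly increasing. Then $U(u)$ is integrable in $y$ and uniformly continuous, so it tends to zero. Hence $u$ converges to critical points as $y\to\pm\infty$, and it defines a $W$-segment.

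Conversely, on a $W$-segment, \eqref{HJ} is a first order equation for $F'$. Its right side is Lipschitz and is positive except at the two ends. So it has a solution running from one end to the other, unique up to translation.
\end{proof}

\begin{lm}\label{extremal}
Let $\K$ be a nonempty compact set of solutions with values in $K$, invariant under translations. If $v\in\K$ maximizes or minimizes $e\cdot w(v(0))$ over $\K$, then $e\cdot(w\circ v)$ is constant, and $v$ is a vacuum or a soliton.
\end{lm}

\begin{proof}
By translation invariance, $e\cdot(w\circ v)$ has a global extremum at $0$. Apply the strong maximum principle to \eqref{linear}, and then Lemma \ref{one-dim}.
\end{proof}

\section{Key examples}

The examples in this section use the flat metric. They show how the main theorems reduce the equation to the monodromy of $W$.

\begin{ex}[\bf The deformed $A_N$ superpotential]\label{ZN}
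Let $W=x-x^{N+1}/(N+1)$ with $N\ge3$. The critical points are the $N$th roots of unity, and the critical values lie on the circle of radius $N/(N+1)$. Over the disc bounded by this circle, $W$ has $N+1$ sheets. The closure of the sheet through $0$ contains $[0,1]$, so by symmetry it contains all the critical points. The closure of any other sheet contains at most one. Indeed, otherwise the two closed sheets would enclose a point with $|W|>N/(N+1)$, against the maximum principle.

Thus the $W$-polygons correspond to the sets of at least three roots of unity. Up to translation, the complete list of solutions on $\C$ consists of $N$ vacua, one soliton for each pair of vacua, and one family $\R^{k-3}$ for each set of $k\ge3$ vacua.
\end{ex}

\begin{ex}[\bf Fermat polynomials and cylinders]
If $W=\sum_jW_j(x_j)$ with each $W_j$ a polynomial of degree at least $3$, the system decouples. Theorem \ref{main2} then lists all its solutions on $\C$. This covers the linear perturbations of Fermat polynomials used in \cite{FJR2}. A solution in $\M(P,\sigma)$ is injective, so it is never periodic. Hence, for these superpotentials, every solution on a flat cylinder $\R\times S^1$ of any circumference is independent of the angle.
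\end{ex}

\begin{ex}[\bf Allen--Cahn junctions]
The integrands $\frac14|\nabla u|^2+|W'(u)|^2$ and $|u_{\bar z}+\overline{W'(u)}|^2$ differ by a divergence. So solutions of \eqref{witten} minimize the first one under compactly supported variations. Example \ref{ZN} gives minimizing entire solutions of the Allen--Cahn system with potential $|1-u^N|^2$, joining any $k\ge3$ of the $N$ phases. Minimizers with three phases, for much more general potentials, were constructed in \cite{BGS,AG,SS}.
\end{ex}

\section{Bounded solutions near infinity}

In this section $u$ is a bounded solution which is neither a vacuum nor a soliton, and $f$ is a potential. Let $K$ be the closure of the image of $u$, and let $A,\gamma,\kappa$ be as in Lemma \ref{basic}. Let $P$ be the closed convex hull of $\nabla f(\R^2)$, with support function $s_P(z)=\max_{p\in P}p\cdot z$. For unit vectors we have $s_P(e)=\sup f_e$, so
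\begin{equation}\label{upper}
f(z+z')\le f(z)+s_P(z').
\end{equation}

\begin{lm}\label{hull}
The set $P$ is a polygon with nonempty interior and with vertices in $A$. The map $\nabla f$ takes values in $\Int P$.
\end{lm}

\begin{proof}
Apply Lemma \ref{extremal} to the closure of the set of translates of $u$. We get a vacuum or a soliton $v$ with $e\cdot(w\circ v)\equiv s_P(e)$. The closure of its image contains a critical point in $K$. So $s_P(e)$ is attained on $A\cap P$ for every $e$, and $P=\conv(A\cap P)$. By Lemma \ref{one-dim}, no $f_e$ is constant. Hence $P$ does not lie in a line, and by \eqref{linear} no $f_e$ attains its supremum.
\end{proof}

\subsection*{Approximate convexity}

\begin{lm}\label{bump}
For every $\eta>0$ there is a constant $C_\eta$ with the following property. Let $e$ be a unit vector, and let $s\in\R$ satisfy $|s-e\cdot p|\ge\eta$ for all $p\in A$. For any $z$, put $\psi(t)=f(z+te)-st$. Then
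$$
\psi(t_2)\le\max\{\psi(t_1),\psi(t_3)\}+C_\eta\qquad\text{whenever }t_1<t_2<t_3 .
$$
\end{lm}

\begin{proof}
Put $\kappa'=\kappa\eta^\gamma$ and $\Lambda=\sup|\nabla f|$. Wherever $f_e=s$, we have $\Delta f\ge\kappa'$. Let $e^\perp$ be a unit vector orthogonal to $e$. The function
$$
\Psi(t,y)=f(z+te+ye^\perp)-st-\kappa'y^2/4
$$
attains its maximum on $[t_1,t_3]\times\R$. At an interior maximum we would have $f_e=s$, and hence $\Delta\Psi\ge\kappa'/2$, which is impossible. On the boundary, $\Psi(t_j,y)\le\psi(t_j)+\Lambda|y|-\kappa'y^2/4\le\psi(t_j)+\Lambda^2/\kappa'$.
\end{proof}

\begin{prop}\label{radial}
As $|z|\to\infty$ we have
$$
f(z)=s_P(z)+o(|z|),\qquad z\cdot\nabla f(z)=s_P(z)+o(|z|).
$$
\end{prop}

\begin{proof}
Fix $e$, and choose $s<s_P(e)$ outside the finite set $e\cdot A$. By the proof of Lemma \ref{hull}, there are arbitrarily long segments in the direction $e$ on which $f_e>(s+s_P(e))/2$. On a line containing a long enough segment, we find $t_1<t_2$ with $\psi(t_2)>\psi(t_1)+C_\eta$. Lemma \ref{bump} then gives $\psi(t)\ge\psi(t_2)-C_\eta$ for all $t>t_2$. Since $f$ is Lipschitz, $\liminf_{t\to+\infty}f(te)/t\ge s$. Together with \eqref{upper}, this shows that $f(te)/t\to s_P(e)$. The convergence is uniform in $e$, again because $f$ is Lipschitz.

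For the second formula, let $\K_e$ be the set of limits of translates $u(z_n+\cdot)$ with $|z_n|\to\infty$ and $z_n/|z_n|\to e$. It is compact and invariant under translations. Let $m$ be the minimum of $e\cdot w(v(0))$ over $\K_e$. It is enough to show that $m=s_P(e)$.

Suppose that $m<s_P(e)$, and choose $s\in(m,s_P(e))$ outside $e\cdot A$. Let $v=\lim u(z_n+\cdot)$ be a minimizer. By Lemma \ref{extremal}, $e\cdot(w\circ v)\equiv m$. Put $e_n=z_n/|z_n|$ and $\psi_n(t)=f(te_n)-st$. Lemma \ref{bump} applies to $\psi_n$ for large $n$, with a fixed $\eta$. But $\psi_n(|z_n|)-\psi_n(0)\to+\infty$ by the first formula, while
$$
\psi_n(|z_n|)-\psi_n(|z_n|+T)\to(s-m)T
$$
for every fixed $T$. For large $T$ this is a contradiction.
\end{proof}

In particular, $\nabla f(z)$ approaches $\partial P$ as $z\to\infty$. It tends to the vertex $p_i$ uniformly in every closed subcone of $N_i\cup\{0\}$.

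\subsection*{The polygon of a solution}

\begin{prop}\label{section}
There is a unique continuous section $\sigma:P\to K$ of $w$ with $u=\sigma\circ\nabla f$. The map $\nabla f$ is onto $\Int P$. The section $\sigma$ takes the vertices of $P$ to critical points, and takes no interior point to a critical point.
\end{prop}

\begin{proof}
By Proposition \ref{radial}, the map $\nabla f:\R^2\to\Int P$ is proper. For $p\in\Int P$ we have $z\cdot(\nabla f(z)-p)>0$ when $|z|$ is large. So $\nabla f$ has degree one, and it is onto.

Let $\Omega$ be the component of $w^{-1}(\Int P)$ containing $u(\C)$, oriented so that $w$ preserves orientation. Then $u:\C\to\Omega$ is proper; let $d$ be its degree. If $p$ is a regular value of $\nabla f$, every point of $\Omega\cap w^{-1}(p)$ is a regular value of $u$. Counting the preimages of $p$ with signs gives
$$
1=\sum_{x\in\Omega\cap w^{-1}(p)}d .
$$
So $d=1$, and $\Omega\cap w^{-1}(p)$ is a single point. In particular $u$ is onto $\Omega$, and $\Omega\subset K$. Regular values are dense and $w$ is an open map, so $w|_\Omega$ is injective. It therefore has no critical points. Its inverse $\sigma$ is uniformly continuous by Lemma \ref{basic}(3), and so it extends to $P$.

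For $e\in N_i$, the translates $u(te+\cdot)$ converge to the constant map $\sigma(p_i)$ as $t\to+\infty$. This limit is a solution, so $\sigma(p_i)$ is a critical point.
\end{proof}

\begin{prop}\label{finite}
For each vertex $p_i$, the number $c_i=\inf_z(f(z)-p_i\cdot z)$ is finite.
\end{prop}

\begin{proof}
Put $g=f-p_i\cdot z$. By \eqref{upper}, $g$ is nonincreasing in every direction in $N_i$. Choose a closed sector $S=\{m_1\ge0,\ m_2\ge0\}$, where $m_1,m_2$ are affine functions with linearly independent unit gradients, such that all directions of $S$ lie in $N_i$. Place its apex so far out, in one of these directions, that $p_i$ is the point of $A$ closest to $\nabla f(z)$ for all $z\in S$. Then
$$
\Delta g\ge\kappa|\nabla g|^\gamma\quad\text{on }S .
$$
Let $a=(2-\gamma)/(\gamma-1)>0$, so that $(a+1)\gamma=a+2$, and put $B=M(m_1^{-a}+m_2^{-a})$. With $m=\min(m_1,m_2)$, we have $\Delta B\le CMm^{-a-2}$ and $|\nabla B|\ge C^{-1}Mm^{-a-1}$. Since $\gamma>1$, it follows that $\Delta B<\kappa|\nabla B|^\gamma$ for large $M$.

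Hence $g-B$ has no local maximum in $\Int S$, and it tends to $-\infty$ at $\partial S$. Fix $z_0\in\Int S$. For every $R>|z_0|$ there is then a point $z_R\in S$ with $|z_R|=R$ and $g(z_R)\ge g(z_0)-B(z_0)$. For any $z$, we have $z_R-z\in N_i$ when $R$ is large. Therefore $g(z)\ge g(z_R)\ge g(z_0)-B(z_0)$.
\end{proof}

Put $\ell_i(z)=p_i\cdot z+c_i$. Then $f\ge\ell_i$ for all $i$, and by \eqref{upper} the function $f-s_P$ is bounded.

\begin{prop}\label{ends}
The pair $(P,\sigma)$ is a $W$-polygon, and the following hold.
\begin{enumerate}
\item If $n$ is the outer unit normal of an edge $E$, then $u(tn+\cdot)$ converges to a soliton of $(E,\sigma|_E)$ as $t\to+\infty$.
\item If $z_n\in N_i$ and $\dist(z_n,\partial N_i)\to\infty$, then $(f-\ell_i)(z_n)\to0$ and $\nabla f(z_n)\to p_i$.
\item If $\nabla f(z_n)\to p_i$, then $(f-\ell_i)(z_n)\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E=[p_i,p_j]$. The function $f(z+tn)-ts_P(n)$ is nonincreasing in $t$, and is at least $\max\{\ell_i(z),\ell_j(z)\}$. So it converges to a function $f_E\ge\max\{\ell_i,\ell_j\}$. By Lemma \ref{basic}(4), the translates $u(tn+\cdot)$ converge in $C^\infty_{loc}$ to the solution $\sigma\circ\nabla f_E$. Since $n\cdot\nabla f_E\equiv s_P(n)$, this solution is constant in the direction $n$, and $\nabla f_E$ takes values in $E$. The lower bound on $f_E$ forces $\nabla f_E$ to approach both ends of $E$. By Lemma \ref{one-dim}, the limit is a soliton with segment $E$. This proves (1), and shows that $\sigma$ takes no inner point of $E$ to a critical point. With Proposition \ref{section}, it follows that $(P,\sigma)$ is a $W$-polygon.

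In (2), for any fixed $z$ we have $z_n-z\in N_i$ for large $n$. So $\limsup(f-\ell_i)(z_n)\le(f-\ell_i)(z)$, and the infimum of the right side is zero. A nonnegative function with bounded Hessian satisfies $|\nabla g|^2\le Cg$. Applied to $g=f-\ell_i$, this gives $\nabla f(z_n)\to p_i$.

In (3), we have $z_n\to\infty$, because $\nabla f$ takes values in $\Int P$. No subsequence stays at bounded distance from the ray through the normal of an edge. Indeed, by (1), $\nabla f(z_n)$ would then accumulate at an inner point of that edge. So every subsequence has a further subsequence as in (2), and its index must be $i$.
\end{proof}

\section{Uniqueness and existence of the solutions}

We fix a $W$-polygon $(P,\sigma)$ with vertices $p_1,\dots,p_k$. Suppose that a solution $u:\C\to\sigma(P)$ has a potential $f$ for which all the numbers $c_i=\inf(f-p_i\cdot z)$ are finite. Then the closed convex hull of $\nabla f(\R^2)$ contains every $p_i$, by \eqref{upper}. So the results of Section 4 apply to $u$, and the polygon they produce is $(P,\sigma)$. We call such an $f$ a \emph{potential of type $c$}. It satisfies \eqref{HJ}.

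\subsection*{The comparison principle}

The next inequality gives uniqueness and convexity at once. We write $\langle z\rangle=(1+|z|^2)^{1/2}$.

\begin{prop}\label{comparison}
Let $f$ and $f'$ be potentials of types $c$ and $c'$. Then for all $z_1,z_2$,
$$
f\Bigl(\frac{z_1+z_2}{2}\Bigr)\le\frac{f'(z_1)+f'(z_2)}{2}+\max_i(c_i-c_i').
$$
\end{prop}

\begin{proof}
For $\lambda>1$ put $g(z)=\lambda f'(z/\lambda)$. Then $\Delta g=\lambda^{-1}H(\nabla g)$ and $g\ge p_i\cdot z+\lambda c_i'$. Write $z_0=(z_1+z_2)/2$ and
$$
D(z_1,z_2)=f(z_0)-\tfrac12\bigl(g(z_1)+g(z_2)\bigr).
$$
The functions $f-s_P$ and $g-s_P$ are bounded and $s_P$ is convex, so $D$ is bounded above. For $\epsilon>0$, let $(z_1,z_2)$ be a maximum point of $D-\epsilon\langle z_1\rangle-\epsilon\langle z_2\rangle$. Then $D(z_1,z_2)\to\sup D$ as $\epsilon\to0$.

Put $q=\nabla f(z_0)$. The first derivative test gives $\nabla g(z_j)=q+O(\epsilon)$ for $j=1,2$. The second derivative test, applied to simultaneous translations of $z_1$ and $z_2$, gives
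$$
H(q)=\Delta f(z_0)\le\tfrac12\bigl(\Delta g(z_1)+\Delta g(z_2)\bigr)+O(\epsilon)=\lambda^{-1}H(q)+O(\epsilon).
$$
Hence $H(q)\to0$, and along a subsequence $q$ tends to a vertex $p_i$. By Proposition \ref{ends}(3), $f(z_0)-p_i\cdot z_0\to c_i$. On the other hand, $\frac12(g(z_1)+g(z_2))\ge p_i\cdot z_0+\lambda c_i'$. So $\sup D\le\max_i(c_i-\lambda c_i')$. Now let $\lambda\to1$.
\end{proof}

\begin{prop}\label{convex}
A potential of type $c$ has positive definite Hessian.
\end{prop}

\begin{proof}
Taking $f'=f$ in Proposition \ref{comparison} shows that $f$ is convex. Suppose that $\nabla f_e(z_0)=0$ for some $e$ and $z_0$. By \eqref{linear}, the function $\xi=\partial_zf_e$ satisfies $|\xi_{\bar z}|\le C|\xi|$. It is not identically zero, since $f_e$ is not constant. By the similarity principle \cite{V}, such a function has isolated zeros, and near each of them it is a holomorphic function times a continuous nonvanishing one. So $\xi$ has positive winding number around $z_0$. But $2\operatorname{Re}(e\xi)=f_{ee}\ge0$, a contradiction.
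\end{proof}

\subsection*{Construction of the solutions}

Fix $c\in\R^k$, and put $\ell_i=p_i\cdot z+c_i$ and $\ell=\max_i\ell_i$. Each $\ell_i$ solves \eqref{HJ}. We need a supersolution with the same asymptotics as $\ell$.

\begin{lm}\label{barrier}
There is a smooth function $V$ with $\nabla V\in P$, $\Delta V\le H(\nabla V)$ and $\ell\le V\le\ell+C$, such that $V-\ell_i\to0$ along every ray in $N_i$ from the origin. The constant $C$ does not depend on $c$.
\end{lm}

\begin{proof}
Take $\gamma$ as in \eqref{lower} and $a=(2-\gamma)/(\gamma-1)$, so that $\gamma=(a+2)/(a+1)$. For $\tau>0$, define $V>\ell$ by
$$
\sum_{i=1}^k d_i^{-a}=1,\qquad d_i=1+\frac{V-\ell_i}{\tau}>1 .
$$
The implicit function theorem shows that $V$ is smooth. The smallest $d_i$ is at most $k^{1/a}$, so $V\le\ell+\tau(k^{1/a}-1)$. Along a ray in $N_i$ we have $d_l\to\infty$ for $l\ne i$, and therefore $d_i\to1$.

Put $\theta_i=d_i^{-a-1}/\sum_ld_l^{-a-1}$. Differentiating the defining equation gives
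$$
\nabla V=\sum_i\theta_ip_i,\qquad
\Delta V=\frac{a+1}{\tau}\sum_i\frac{\theta_i}{d_i}\,|p_i-\nabla V|^2 .
$$
Since $\sum_ld_l^{-a-1}\le1$, we have $\theta_i\ge d_i^{-a-1}$, and so $\theta_i/d_i\le\theta_i^\gamma$. At a given point let $\theta_m$ be the largest weight, and put $\epsilon=1-\theta_m$. Then $|p_m-\nabla V|\le\epsilon\operatorname{diam}P$. Hence
$$
\Delta V\le\frac{C_1}{\tau}\Bigl(\epsilon^2+\sum_{i\ne m}\theta_i^\gamma\Bigr)\le\frac{2C_1}{\tau}\,\epsilon^\gamma ,
$$
where $C_1$ depends only on $P$ and $\gamma$.

Each $p_l$ is a vertex, so there are a unit vector $e_l$ and a constant $\delta>0$ with $e_l\cdot(p_l-p_i)\ge\delta$ for all $i\ne l$. Thus $|\nabla V-p_l|\ge\delta(1-\theta_l)\ge\delta\epsilon$ for every $l$. By \eqref{lower}, $H(\nabla V)\ge\kappa\delta^\gamma\epsilon^\gamma$. It is enough to take $\tau=2C_1/(\kappa\delta^\gamma)$.
\end{proof}

\begin{prop}\label{existence}
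There is a potential $f$ of type $c$ with $\ell\le f\le V$.
\end{prop}

\begin{proof}
Extend $H$ to a bounded Lipschitz function on $\R^2$ by composing it with the nearest point projection to $P$. By the Schauder fixed point theorem, the problem
$$
\Delta f_R=H(\nabla f_R)\ \text{ on }\{|z|<R\},\qquad f_R=V\ \text{ on }\{|z|=R\}
$$
has a classical solution. Because $H$ is Lipschitz, the differences $f_R-\ell_i$ and $V-f_R$ are supersolutions of linear equations with bounded first order coefficients and no zeroth order term. Hence $\ell\le f_R\le V$.

On unit discs, the oscillation and the Laplacian of $f_R$ are uniformly bounded. Interior estimates \cite{GiT} then bound $\nabla f_R$ in $C^{1,\alpha}$, uniformly at distance at least $1$ from the boundary. A subsequence converges to an entire solution $f$ of \eqref{HJ} with the same bounds and with $\ell\le f\le V$.

We claim that $\nabla f\in\Int P$. For any $C^2$ solution $g$ of \eqref{HJ}, the derivative $g_e$ lies in $W^{2,2}_{loc}$ and satisfies $|\Delta g_e|\le C|\nabla g_e|$ almost everywhere. So it obeys the strong maximum principle \cite[Theorem 9.6]{GiT}. Let $M=\sup f_e$, and choose $z_n$ with $f_e(z_n)\to M$. A subsequence of $f(z_n+\cdot)-f(z_n)$ converges in $C^2_{loc}$ to a solution $g$, and $g_e\equiv M$. Since $f-s_P$ is bounded, we have $f(z+te)-f(z)\le ts_P(e)+C$ for all $z$ and all $t\ge0$. The same holds for $g$, so $M\le s_P(e)$. If $f_e=s_P(e)$ at some point, then $f_e$ is constant. This is impossible, because $f-s_P$ is bounded and $P$ has nonempty interior. The claim follows.

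Since $H$ is smooth on $\Int P$, the function $f$ is smooth, and $\sigma\circ\nabla f$ is a solution of \eqref{witten}. The inequalities $\ell_i\le f\le V$ and Lemma \ref{barrier} show that $f$ has type $c$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main1}]
Existence is Proposition \ref{existence}. Proposition \ref{comparison} with $z_1=z_2$ gives uniqueness and the inequality $\sup|f_c-f_{c'}|\le\max_i|c_i-c_i'|$. The reverse inequality holds because the $c_i$ are infima. With Lemma \ref{barrier}, this proves (3). Part (1) follows from Propositions \ref{section} and \ref{convex}, and part (2) from Proposition \ref{ends}.

Potentials are unique up to constants, so $c\mapsto u_c$ induces a bijection from $\R^k/\R(1,\dots,1)$ to $\M(P,\sigma)$. It is continuous by (3) and Lemma \ref{basic}(4). Conversely, suppose that $u_{c^n}\to u_c$. After adding constants to the $c^n$, we may assume that $f_{c^n}(0)=f_c(0)$, so that $f_{c^n}\to f_c$ locally uniformly. Then $c_i^n\le f_c(0)$ for all $i$. If $c_i^n\to-\infty$ along a subsequence, (3) would give $f_c\le\max_{l\ne i}p_l\cdot z+C'$. This contradicts $f_c\ge p_i\cdot z+c_i$ on $N_i$. So the sequence $c^n$ is bounded. Every limit point $c'$ has $f_{c'}=f_c$, and hence $c'=c$.

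Finally, translation by $z_0$ replaces $c_i$ by $c_i+p_i\cdot z_0$. The quotient by translations is therefore $\R^k$ modulo the three-dimensional space of affine functions on the vertices.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main2}]
The first statement follows from Propositions \ref{finite} and \ref{ends} and Theorem \ref{main1}.

The second is a Keller--Osserman bound, like the interior estimates of \cite{FJR1}. Let $W$ have degree $r\ge3$, and put $v=|u|^2$. Equation \eqref{witten} gives $\Delta u=4\overline{W''(u)}W'(u)$. Therefore
$$
\Delta v\ge8\operatorname{Re}\bigl(\overline{uW''(u)}\,W'(u)\bigr)\ge\kappa v^{r-1}-C
$$
for positive constants $\kappa,C$ depending only on $W$. On the unit disc around any point $z_0$, the function $B=M(1-|z-z_0|^2)^{-2/(r-2)}$ satisfies $\Delta B<\kappa B^{r-1}-C$ once $M$ is large. At a maximum point of $v-B$ we must then have $v<B$. So $v(z_0)<M$.
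\end{proof}

We end this section with the infinitesimal form of uniqueness. Let $f=f_c$. A variation $\xi$ of $u_c$ solves the linearized Witten equation if and only if $dw(\xi)=\nabla v$ for a function $v$ with
$$
Lv:=\Delta v-(\nabla H)(\nabla f)\cdot\nabla v=0 .
$$

\begin{prop}\label{infinitesimal}
Consider the bounded solutions $v$ of $Lv=0$ such that, for every $i$, the value $v(z)$ has a limit as $\nabla f(z)\to p_i$. Such a solution is determined by its $k$ limits. For a triangle, these solutions are spanned by $1$ and the two partial derivatives of $f$.
\end{prop}

\begin{proof}
Put $v_0=f-z\cdot\nabla f$. A direct computation gives $Lv_0=-H(\nabla f)$. By convexity, $v_0(z)=\inf_{z'}(f(z')-\nabla f(z)\cdot z')$, so $\min_ic_i\le v_0\le f(0)$.

Suppose that all the limits of $v$ vanish, and fix $\delta>0$. At a maximum point of $v-\delta v_0-\epsilon\langle z\rangle$ we have $\delta H(\nabla f)\le O(\epsilon)$. As $\epsilon\to0$, the gradient of $f$ at these points approaches the vertices. Thus $\sup(v-\delta v_0)\le\delta\sup|v_0|$. Letting $\delta\to0$ gives $v\le0$, and the same applies to $-v$. The last statement follows by counting dimensions.
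\end{proof}

\section{The algebra of the infrared and the Fukaya--Seidel category}

We now assume the hypotheses of Theorem \ref{main3}. All vector spaces are over $\F_2$. Let $p_1,\dots,p_n$ be the values of $w$ at the critical points. We call the second coordinate $y$ of $\R^2$ the \emph{height}. Choosing a generic half-plane is the same as multiplying $W$ by a generic phase and using the half-plane $\operatorname{Re}z\ge0$. We may therefore assume the following.
\begin{itemize}
\item[(G1)] The heights of the $p_i$ satisfy $y_1<\dots<y_n$.
\item[(G2)] Two lines joining disjoint pairs of the $p_i$ never meet at the height of a fifth one.
\end{itemize}

\subsection*{The two algebras}

Far to the right, $w$ is a trivial covering. Let $\Sigma$ be the set of its sheets there. The horizontal ray going right from $p_i$ has two lifts which start at the critical point. They end in two sheets, which form the vanishing cycle $V_i\subset\Sigma$.

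\begin{df}
The \emph{directed Fukaya--Seidel algebra} is $\A=\bigoplus_{i\le j}\A_{ij}$. Here $\A_{ii}$ is spanned by a unit, and for $i<j$ the space $\A_{ij}$ has basis $V_i\cap V_j$. The product of $a\in V_i\cap V_j$ and $a'\in V_j\cap V_l$ is $a\in V_i\cap V_l$ if $a=a'$, and is zero otherwise. All other operations vanish.
\end{df}

This is Seidel's definition for fibers of dimension zero \cite{Se}. The Fukaya--Seidel category is the derived category of $\A$.

A \emph{path} is a polygonal line whose vertices are among the $p_i$ and have increasing heights. It is \emph{convex} if it is the right side of its convex hull. A \emph{lift} of a subset of $\R^2$ is a continuous section of $w$ over it. A \emph{chain} is a convex path together with a lift which takes its vertices to critical points. Equivalently, it is a convex path with a soliton on each edge. For $i<j$, let $R_{ij}$ have as basis the chains from $p_i$ to $p_j$. Let $R_{ii}$ be spanned by a unit, and put $R=\bigoplus_{i\le j}R_{ij}$.

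We recall the operations on $R$ from \cite{GMW1,KKS}. In general the solitons between two vacua generate a complex, whose differential counts solutions interpolating between solitons. By Theorem \ref{main2}, this differential is zero here.

A \emph{half-plane web} is the corner locus, in $\operatorname{Re}z\ge0$, of a function $\max_{i\in I}(p_i\cdot z+c_i)$. Its faces are labelled by indices $i$. It is \emph{taut} if its deformation type has dimension two, so that it can only be dilated and translated along the boundary. The faces around a boundary vertex form a convex path, and so do the unbounded faces. The faces around an interior vertex form a convex polygon. Given a soliton on each edge of such a polygon, let $\beta$ be the number modulo $2$ of rigid solutions, up to translation, that are asymptotic to these solitons.

\begin{df}
For chains $\Gamma_1,\dots,\Gamma_k$ placed end to end, $m_k(\Gamma_1,\dots,\Gamma_k)$ is the following sum. It runs over the deformation types of taut webs whose boundary vertices, read upwards, carry the paths of $\Gamma_1,\dots,\Gamma_k$, and over all assignments of solitons to the edges which extend those of the $\Gamma_l$. Each term is the chain read off the unbounded edges, multiplied by the product of $\beta$ over the interior vertices. The space $R$ with these operations is the \emph{algebra of the infrared}.
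\end{df}

A $W$-polygon is determined by the lift of any one of its edges. So Theorems \ref{main1} and \ref{main2} give
\begin{equation}\label{beta}
\beta=1\ \text{ if the solitons bound a $W$-triangle, and }\ \beta=0\ \text{ otherwise.}
\end{equation}

Suppose that $\Gamma$ and $\Gamma'$ are paths with the same ends, and that $\Gamma'$ lies weakly to the right of $\Gamma$. We write $[\Gamma,\Gamma']$ for the closed region between them. Suppose further that $\Gamma$ is lifted. We say that $\Gamma$ \emph{sweeps} to $\Gamma'$ if its lift extends over $[\Gamma,\Gamma']$, with critical points exactly over the vertices of $\Gamma$ and $\Gamma'$. The extension is then unique, and it gives $\Gamma'$ a lift.

\begin{prop}\label{operations}
We have $m_k=0$ for $k\ge3$. The other operations are as follows.
\begin{enumerate}
\item Let $\Gamma$ be a chain from $p_i$ to $p_j$. For $i<v<j$ with $p_v$ to the right of $\Gamma$, let $\Gamma^v$ be the right side of $\conv(\Gamma\cup\{p_v\})$. Then $m_1\Gamma$ is the sum of those $\Gamma^v$ to which $\Gamma$ sweeps.
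\item Let $\Gamma'$ be the right side of the convex hull of the concatenation $\Gamma_1\Gamma_2$. Then $m_2(\Gamma_1,\Gamma_2)=\Gamma'$ if $\Gamma_1\Gamma_2$ sweeps to $\Gamma'$, and $m_2(\Gamma_1,\Gamma_2)=0$ otherwise.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{beta}, only webs whose interior vertices are trivalent contribute. Suppose that such a web has $k$ boundary vertices, and $\nu$ faces which do not meet the boundary. By (G1), $k\ge1$. The positions of the boundary vertices determine the $c_i$ of all faces which meet the boundary, up to a common constant. The other $\nu$ constants are free, and trivalent vertices persist under small changes. So the deformation type has dimension $k+\nu$. For a taut web, $(k,\nu)$ is $(1,1)$ or $(2,0)$.

In the first case we can normalize so that $c_l=0$ on the vertices of $\Gamma$, and $c_v=-1$ on the extra face. This face is nonempty and misses the boundary exactly when $i<v<j$ and $p_v$ is to the right of $\Gamma$. The interior vertices correspond to the triangles joining $p_v$ to the edges of $\Gamma$ visible from it. They triangulate the region between $\Gamma$ and $\Gamma^v$.

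In the second case let $p_j$ be the common end of $\Gamma_1$ and $\Gamma_2$. We can normalize so that $c_l=-|y_l-y_j|$, and so there is exactly one deformation type. Its interior vertices correspond to the cells of a subdivision of the region between $\Gamma_1\Gamma_2$ and $\Gamma'$. For each cell, the points $(p_l,|y_l-y_j|)\in\R^3$ over its vertices are coplanar. A cell cannot have three vertices on one $\Gamma_s$, since their plane corresponds to a boundary vertex of the web. A cell with four vertices would therefore have two on each of $\Gamma_1\setminus\{p_j\}$ and $\Gamma_2\setminus\{p_j\}$. The lines through these pairs would meet at height $y_j$, or would both be horizontal. This is excluded by (G1) and (G2), so all the cells are triangles.

In both cases, by \eqref{beta}, an assignment of solitons contributes exactly when all the triangles lift to $W$-triangles which agree along common edges. Such lifts glue to a lift of the region as in the definition of sweeping. Conversely, such a lift of the region restricts to them.
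\end{proof}

\subsection*{The cohomology of $R$}

At an inner vertex of a chain, the two edges cut a small disc into a left sector and a right sector. The map $w$ has local degree two at the critical point over this vertex. So the lift of one edge, continued across the two sectors, arrives at the two different lifts of the other edge. Hence the lift of the chain extends over exactly one of the sectors. Accordingly we call the vertex a \emph{left corner} or a \emph{right corner}. A chain is \emph{tight} if all its corners are right corners.

We will use the following construction three times. Suppose that all corners of a chain are on one side. Within the heights of the chain, continue its lift along each horizontal line towards that side, and stop on reaching a critical point. This is possible because $w$ is proper. We get a finite set of \emph{stopping points} among the $p_l$, and a continuous lift of that side of the strip, minus the open horizontal rays beyond the stopping points. In the same way, a sheet in $\Sigma$ can be continued to the left.

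For a tight chain $\Gamma$, let $T(\Gamma)$ be the set of stopping points on its right. Call $\Gamma$ \emph{free} if it is tight and $T(\Gamma)=\emptyset$. Let $D(\Gamma)$ be the closed region to the right of $\Gamma$, between the heights of its ends. Then $\Gamma$ is free exactly when its lift extends over $D(\Gamma)$ with no new critical points. In that case it determines a sheet $a(\Gamma)\in\Sigma$.

\begin{lm}\label{free}
The map $\Gamma\mapsto a(\Gamma)$ is a bijection from the free chains from $p_i$ to $p_j$ onto $V_i\cap V_j$.
\end{lm}

\begin{proof}
The upper and lower boundary rays of $D(\Gamma)$ show that $a(\Gamma)\in V_i\cap V_j$. Given $a\in V_i\cap V_j$, continue it to the left in the strip $y_i\le y\le y_j$. The set $B$ of stopping points contains $p_i$ and $p_j$. The right side of $\conv B$, with the resulting lift, is a free chain with sheet $a$. Conversely, if $\Gamma$ is free with sheet $a$, then its vertices lie in $B$ and $D(\Gamma)$ contains no other point of $B$. So $\Gamma$ is the right side of $\conv B$.
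\end{proof}

Let $Q\subset\R^2$ be compact and convex, and let $T$ be a finite set disjoint from $Q$. Call $S\subset T$ \emph{admissible} if $\conv(Q\cup S)\cap T=S$ and no $s\in S$ lies in the convex hull of $Q\cup(S\setminus\{s\})$. Subsets of admissible sets are admissible. Let $C(Q,T)$ be the complex spanned by the admissible sets, including the empty one. Its differential sends $S$ to the sum of the admissible sets obtained by adding one point. The next lemma is a case of the contractibility of the complex of free sets of a convex geometry \cite{ER}.

\begin{lm}\label{acyclic}
If $T\ne\emptyset$, then $C(Q,T)$ is acyclic.
\end{lm}

\begin{proof}
This is clear if $|T|=1$, and we argue by induction. Among the points of $T$ farthest from $Q$, choose an extreme point $t$ of their convex hull. Since the distance to $Q$ is a convex function, $t$ is not in the convex hull of $Q\cup(T\setminus\{t\})$. The admissible sets containing $t$ span a subcomplex, with quotient $C(Q,T\setminus\{t\})$. If $\conv(Q\cup\{t\})$ contains another point of $T$, the subcomplex is zero. Otherwise it is $C(\conv(Q\cup\{t\}),T\setminus\{t\})$. By induction, both the subcomplex and the quotient are acyclic.
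\end{proof}

\begin{prop}\label{splitting}
For $i<j$ there is an isomorphism
$$
(R_{ij},m_1)\cong\bigoplus_{\Gamma_0}C(\conv\Gamma_0,T(\Gamma_0)),
$$
where $\Gamma_0$ runs over the tight chains from $p_i$ to $p_j$. The empty set in the summand of $\Gamma_0$ corresponds to $\Gamma_0$.
\end{prop}

\begin{proof}
Let $\Gamma_0$ be tight, and let $\sigma_0$ be the continuation of its lift to the right. For an admissible set $S$, let $\Gamma_S$ be the right side of $\conv(\Gamma_0\cup S)$. The only stopping points in $[\Gamma_0,\Gamma_S]$ are the points of $S$, and they are vertices of $\Gamma_S$. So $\sigma_0$ is defined on this region, and $\Gamma_0$ sweeps to $\Gamma_S$. The chain $\Gamma_S$ has left corners at the points of $S$. Its other corners are corners of $\Gamma_0$, and they remain right corners.

We show that every chain $\Gamma$ arises in this way exactly once. The set $S$ must be the set of its left corners. Cut $\Gamma$ at its right corners, and continue the lift of each piece to the left. Replace the piece by the right side of the convex hull of its two ends and its stopping points. The new pieces lie weakly to the left of the old ones, so together they form a convex path $\Gamma_0$. The continued lifts make $\Gamma_0$ a chain which sweeps to $\Gamma$. Its new corners are right corners by construction. The old right corners remain so, because their enlarged right sectors are covered by lifts that agree along the edges of $\Gamma$. So $\Gamma_0$ is tight, $S$ is admissible, and $\Gamma=\Gamma_S$.

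Any tight chain giving $\Gamma$ has the right corners of $\Gamma$ among its vertices. Between two of these, or an end, its vertices are stopping points of the same continuation, and no other stopping point lies to its right. So it equals $\Gamma_0$.

It remains to compute the differential. Suppose that $\Gamma_S$ sweeps to $(\Gamma_S)^v$. If a corner of $\Gamma_S$ is not a vertex of $(\Gamma_S)^v$, its right sector lies in the swept region, so it is a right corner. Hence all points of $S$ remain vertices. The lift of the swept region continues $\sigma_0$ horizontally. It follows that $p_v\in T(\Gamma_0)$, that $S\cup\{p_v\}$ is admissible, and that $(\Gamma_S)^v=\Gamma_{S\cup\{p_v\}}$. Conversely, if $S\cup\{p_v\}$ is admissible, then $\sigma_0$ sweeps $\Gamma_S$ to $\Gamma_{S\cup\{p_v\}}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main3}]
We first check that $(R,m_1,m_2)$ is a differential algebra. Proposition \ref{splitting} gives $m_1^2=0$. Lifts of adjacent regions glue along their common path. So each bracketing of a triple product is nonzero exactly when $\Gamma_1\Gamma_2\Gamma_3$ sweeps to the right side of its convex hull, and is then equal to that chain.

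For the Leibniz rule, compare the terms indexed by $v$ in $m_1m_2(\Gamma_1,\Gamma_2)$ and in $m_2(m_1\Gamma_1,\Gamma_2)+m_2(\Gamma_1,m_1\Gamma_2)$. Suppose that $p_v$ lies to the right of $\conv(\Gamma_1\Gamma_2)$. Then each side has a term exactly when $\Gamma_1\Gamma_2$ sweeps to the right side of $\conv(\Gamma_1\Gamma_2\cup\{p_v\})$, and these terms agree. Otherwise the first side has no such term. On the second side, $p_v$ is a left corner whose right sector lies in the region to be swept, so the term vanishes.

Define $\pi:R\to\A$ by sending units to units, a free chain $\Gamma$ to $a(\Gamma)$, and every other chain to zero. Every chain occurring in the image of $m_1$ has a left corner, so $\pi m_1=0$. By Proposition \ref{splitting} and Lemma \ref{acyclic}, the free chains form a basis of the cohomology of $R_{ij}$. By Lemma \ref{free}, $\pi$ is a quasi-isomorphism.

Finally, we show that $\pi$ is multiplicative. Let $\Gamma'$ be as in Proposition \ref{operations}(2). The region
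$$
D=D(\Gamma_1)\cup D(\Gamma_2)=[\Gamma_1\Gamma_2,\Gamma']\cup D(\Gamma')
$$
has two decompositions. By the first, $\pi(\Gamma_1)\pi(\Gamma_2)\ne0$ exactly when the lift of $\Gamma_1\Gamma_2$ extends over $D$ with no new critical points. Indeed, the lifts of $D(\Gamma_1)$ and $D(\Gamma_2)$ agree on their common ray exactly when $a(\Gamma_1)=a(\Gamma_2)$. By the second decomposition, the same condition is equivalent to $\pi(m_2(\Gamma_1,\Gamma_2))\ne0$. When it holds, both elements are the sheet in which the lift of $D$ ends. Hence $\pi$ is a quasi-isomorphism of differential algebras.
\end{proof}

\begin{rem}
On the level of Euler characteristics, the sum over convex paths in the definition of $R_{ij}$ is an iterated Picard--Lefschetz formula; see \cite{GMW1,KSS}. Theorem \ref{main3} shows that, in dimension one, the solutions of the Witten equation supply exactly the differential and the product needed to lift this formula to the Fukaya--Seidel category.
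\end{rem}

\end{document}
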